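# Exotic diffeomorphisms of K3 and Enriques surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the smooth Torelli group of the K3 surface is nontrivial. Consequently its Teichmüller space is disconnected. We also prove that the exotic mapping classes of the Enriques surface form an infinitely generated group, and that its K3 double cover does not have the Birman–Hilden property.

## 1. Results

Write Mod(M) = π₀Diff⁺(M). A diffeomorphism is *exotic* if it is topologically, but not smoothly, isotopic to the identity.

The *smooth Torelli group* of a K3 surface X is the kernel of the action of Mod(X) on H²(X;ℤ). Looijenga [Lo] and Raman [Ra] ask whether it is trivial, and its triviality is recorded as an open conjecture in [Ch].

**Theorem A.** *There is a diffeomorphism h of D⁴, equal to the identity near ∂D⁴, with the following property. For every closed smooth 4-manifold X homotopy equivalent to K3, the extension of h by the identity is an exotic diffeomorphism of X. Its class in Mod(X) is central and has order two. In particular, the smooth Torelli group of the K3 surface is nontrivial.*

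The Torelli group acts simply transitively on the components of the Teichmüller space of K3, for complex structures and for Ricci-flat metrics [Lo]. So we obtain:

**Corollary.** *The Teichmüller space of K3 and the space of Ricci-flat metrics on K3 are disconnected.*

Now let Y = X/ε be an Enriques surface. Define three subgroups of Mod(Y):

- 𝒯, the classes with a lift acting trivially on H²(X;ℤ);
- 𝒦 ⊂ 𝒯, the classes with a lift smoothly isotopic to the identity of X;
- ℰ ⊂ 𝒯, the classes topologically isotopic to the identity of Y.

**Theorem B.** *There is a homomorphism Φ: 𝒯 → ⊕_ℕ ℤ/2 that is surjective on 𝒦 and has infinite image on 𝒦 ∩ ℰ. Hence none of 𝒯, 𝒦, ℰ is finitely generated. Moreover, Y contains infinitely many smooth (−2)-spheres that are topologically isotopic but pairwise not smoothly isotopic.*

Looijenga conjectured that the smooth Torelli group of Y is trivial [Ra, §9]. Theorem B shows that this fails even among topologically trivial diffeomorphisms.

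The Birman–Hilden property for X → Y says that 𝒦 = 1, so Theorem A of [Ra] is false in dimension four. Its proof asserts that isotopic invariant complex structures are joined by an invariant family, and this is the step that fails. We use no result of [Ra].

### Previous work

Baraglia and Konno [BK] found the first exotic diffeomorphisms of irreducible closed 4-manifolds; their examples do not include K3. Kronheimer and Mrowka [KM] found one on K3#K3. For K3 itself, Baraglia [Ba] showed that π₁Diff is infinitely generated.

Exotic diffeomorphisms of S⁴ were found in 2026 by Kang, Park and Taniguchi (see the account in [T4, §4]) and in [S4]. The example of Kang–Park–Taniguchi is a deck involution. We borrow that idea, together with Miyazawa's real degree [Mi], and claim no novelty for the existence of exotic diffeomorphisms of S⁴. Nontriviality on S⁴ does not by itself give nontriviality on another manifold. We construct a specific example, compute its invariant in full, and show that it survives in K3.

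For Y, Arabadji and Baykur [AB] showed that a twist along a projective plane can act trivially on homology and nontrivially on π₂. This already contradicts the literal form of Looijenga's conjecture, but such twists do not lie in 𝒯. Homologically trivial *homeomorphisms* of Y were constructed by Galvin and by Cha; see [Ch]. Our Φ is a real, one-parameter analogue of the invariant in [Ba].

Sections 2–4 prove Theorem A. Sections 5–6 prove Theorem B and are independent of them.

## 2. An involution of the standard 4-sphere

### 2.1. The manifold

We use the twin construction of Montesinos and Plotnick. Let (m,c,e) be a basis of H₁(T³), and write T³ = S¹_m × S¹_c × S¹_e. Let V = D² × S¹_e, with ∂D² = S¹_m. Let B³ be a small round ball centred on the core of V. Put

P(m,c) = (S¹_c × (V ∖ int B³)) ∪ (D² × S²).

Attaching P(m,c) along T³ thus means filling the class m with D² × T², and then surgering a loop in the class c.

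The torus S¹_m × S¹_c acts on P(m,c), with an annulus as orbit space. The inner boundary of the annulus consists of two arcs, with isotropy S¹_m and S¹_c, which meet at two fixed points. This description is symmetric in m and c. Replacing c by c+2m changes the framing of the surgery by 2 = 0 in π₁SO(3). Therefore, relative to the boundary,

P(m,c) ≅ P(c,m) ≅ P(m,−c) ≅ P(m,c+2m).  (1)

Let K ⊂ S³ be a knot with exterior E, meridian μ and longitude λ. Let t be the class of S¹ = ℝ/ℤ in S¹ × E. Define

Z(K) = (S¹ × E) ∪ P(μ+λ, t+λ).

This is obtained from S¹ × S³₊₁(K) by surgery on a loop generating H₁, so it is a homology sphere.

**Proposition 2.1.** *If K is the figure-eight knot, then Z(K) is diffeomorphic to S⁴.*

The manifold Z(K) is the Gluck twist of a roll-spun knot, so this also follows from [NS]. We give a direct proof. Its first step uses a lens space surgery, as in work of Teragaito and of Hughes–Kim–Miller.

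*Proof.* Put m_p = t+λ+pμ. Apply the diffeomorphism (t,x) ↦ (t+g(x),x) of S¹ × E, where g: E → S¹ has degree one on μ. It gives Z(K) = (S¹ × E) ∪ P(m₁,m₀). Since m_{p+1} = 2m_p − m_{p−1}, equation (1) lets us replace P(m₁,m₀) by P(m_p,m_{p−1}) for any p.

*Step 1: the trefoil.* Choose p = ±5 so that p-surgery is a lens space. Filling m_p gives a principal circle bundle over this lens space, whose total space has H₁ = ℤ. The total space is therefore (S³ × S¹)/(ℤ/5), with ℤ/5 acting faithfully on S¹. This is a mapping torus of an element of SO(4), hence S¹ × S³. Surgery on a generator of its fundamental group gives S⁴ with either framing. So Z(trefoil) ≅ S⁴.

*Step 2: a framed disc.* The trefoil and the figure-eight are twist knots that differ by two full twists. So the trefoil exterior E contains a circle a on which ±1/2-surgery produces the figure-eight exterior, preserving μ and λ. The longitude α of a, together with two meridians of the trefoil, bounds a twice-punctured disc. Place this surface in {0} × E.

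The circle μ = m₁−m₀ acts with weights (±1,±1) at both fixed points of P(m₁,m₀). Join the two meridians to the two fixed points by paths that project to disjoint arcs in the annulus. The μ-orbits along these paths sweep out two disjoint smooth discs. Adding them to the punctured disc gives an embedded disc D ⊂ Z(trefoil) with boundary α, whose interior misses S¹ × ν(a).

The vector field ∂_t is normal to the punctured disc. The obstruction to extending it over D is the sum of the relative Euler numbers of the two caps. This sum is the self-intersection of the sphere formed by the caps and an annulus in {0} × ∂E. It vanishes because H₂(Z(trefoil)) = 0. So D has the product framing.

*Step 3: the surgery changes nothing.* Let N = (S¹ × ν(a)) ∪ ν(D). By Step 2, rotation in the α direction extends over the 2-handle ν(D). We have ∂N = ∂(D² × F), where F is a punctured torus and the circle rotates D².

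The ±1/2-surgery on a amounts to regluing N by u^{±2}, where

u(z,x) = (e^{2πiθ(x)} z, x)

and θ: F → ℝ/ℤ represents a primitive cohomology class. Homotope θ so that it is supported near a properly embedded arc. Then u becomes the twist along the 2-sphere lying over that arc. Its square is isotopic to the identity, because π₁SO(3) = ℤ/2. Hence Z(figure-eight) ≅ Z(trefoil). ∎

### 2.2. The involution

From now on K is the figure-eight knot, Z = Z(K), Σ = S³₊₁(K) and W = S¹ × Σ. Up to orientation, Σ is the Brieskorn sphere Σ(2,3,7).

Present K as the closure of the braid (σ₁σ₂⁻¹)². Let ρ be the rotation by π about the braid axis. On ∂E it is translation by λ/2, so it extends to Σ. Set

ι(t,x) = (t+½, ρx).

This is a free involution of W. On T³ it is translation by c/2, where c = t+λ. Thus it acts by (−1,id) on the neighbourhood S¹ × B³ of the surgery loop, and it extends by (−1,id) over D² × S². We obtain an orientation-preserving involution ι of Z ≅ S⁴ whose fixed set is a 2-sphere.

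**Lemma 2.2.** *The involution ρ preserves a geometric Seifert structure on Σ and reverses the orientation of the fibres.*

*Proof.* By Meeks–Scott [MS], ρ preserves a geometric structure. Suppose it preserves the fibre orientation. Then it acts trivially on the base orbifold S²(2,3,7), so it is the involution in the circle action. Its branch knot is then the torus knot T(3,7), whose Alexander polynomial has breadth 12.

We compute the branch knot directly. The quotient of K is the unknotted closure K̄ of σ₁σ₂⁻¹, and Σ/ρ is 1/2-surgery on K̄. By the Burau representation, the link formed by K̄ and the axis has Alexander polynomial x+x⁻¹+s+s⁻¹−1, where x is the meridian of the axis. The linking number is 3. So the surgery imposes s = x⁻⁶, and its core has class x³. By the Torres formula, the branch knot has Alexander polynomial

(x⁶+x−1+x⁻¹+x⁻⁶)(x−1)/(x³−1).

This has breadth 10, a contradiction. ∎

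## 3. The real degree

Since ι has a fixed surface in Z, its lifts ι̂ to the spinor bundles satisfy ι̂² = −1.

Let W° be the exterior of the surgery loop in W. The spin structure and the lift extend from W° over W. Of the two spin structures on W, only the product one has ι̂² = −1. So that is the one we obtain.

Let j be the quaternionic structure on spinors, acting by −1 on forms. Then σ = jι̂ is an involution, and we call σ-invariant objects *real*. On M = Z or W, consider the Seiberg–Witten map on real imaginary-valued 1-forms and real spinors:

𝓕(a,φ) = (d\*a, d⁺a − q(φ), Dφ + a·φ).

Real forms are anti-invariant under ι, and M has no anti-invariant real cohomology. The Dirac operator has index zero. So 𝓕 is a compact perturbation of a linear Fredholm operator of index zero.

The usual a priori bounds [BF] give 𝓕 a Leray–Schauder degree deg(M), defined up to sign. This is the invariant introduced in [Mi]. It does not change if we vary the invariant metric, add a real self-dual form to the curvature equation, or add an invariant zeroth-order term to D. The relative sign of two regular zeros is the mod 2 spectral flow of the linearization along the segment between them.

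**Lemma 3.1.** |deg(Z)| = |deg(W)|.

*Proof.* Both manifolds are obtained from W° by attaching a cap along S¹ × S². The caps are D² × S² and S¹ × B³. Each has an invariant metric of positive scalar curvature that is a product near the boundary. Insert a neck of length T.

The anti-invariant real cohomology of W°, of S¹ × S², and of each cap is zero. Together with the Lichnerowicz formula, this has three consequences for operators on real sections.

- On the neck, the linear part of 𝓕 is ∂_s + B with B invertible.
- On either cap with a cylindrical end, the linear part of 𝓕 is invertible.
- On the cylindrical-end manifold W°_∞, the operator d\*+d⁺ is invertible and D has index zero.

Choose a generic real self-dual perturbation supported in W°. Then all L² zeros on W°_∞ are regular. For irreducible zeros this is the usual transversality argument, since ι is free on W°. For the unique reducible zero it holds because D+b is invertible for a generic compactly supported real 1-form b.

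Consider a zero on the closed manifold with neck length T. The Weitzenböck formula and the maximum principle bound |φ| uniformly in T. They also give uniform exponential decay of |φ| away from W°, where the scalar curvature is positive. The operator d\*+d⁺ has an inverse bounded uniformly in T, also with a small exponential weight. So a satisfies the same estimates.

Hence, as T → ∞, zeros subconverge to zeros on W°_∞ and tend to 0 on the cap. Conversely, the linearizations on both pieces are invertible. By the implicit function theorem, each zero on W°_∞ gives exactly one nearby zero for large T, and that zero is regular.

The operator on the cap is the same invertible operator for all zeros. By excision, relative signs can therefore be computed on W°_∞. So the degree, up to sign, does not depend on the cap. ∎

**Proposition 3.2.** |deg(Z)| ∈ {3,5}.

*Proof.* We use the computation of Mrowka–Ozsváth–Yu [MOY]. They take a Seifert metric on Σ(2,3,7) and shift the Dirac operator by a real constant. The reducible solution is then nondegenerate, and there are exactly two irreducible solutions up to gauge, both nondegenerate. Their spinors lie in the two different eigenbundles of Clifford multiplication by the unit vertical vector.

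The map j exchanges these eigenbundles. By Lemma 2.2, so does the spin lift ρ̂. Thus jρ̂ preserves the gauge class of each irreducible solution. It is antilinear, so after multiplying by a constant phase we obtain a real solution x in Coulomb gauge.

Give W the product metric. A solution on W is a closed gradient trajectory of the Chern–Simons–Dirac functional modulo gauge, so it is constant. A gauge transformation between two real irreducible configurations is itself real. Real gauge transformations have the form ±e^{iξ} with ξ anti-invariant.

It follows that the zeros of 𝓕 are exactly 0, ±x and ±jx. They are regular, since the solutions on Σ are nondegenerate. The symmetry j fixes 0 and cyclically permutes the other four zeros, so these four have the same sign. Thus deg(W) = ±1 ± 4. Now apply Lemma 3.1. ∎

## 4. Proof of Theorem A

### 4.1. The family invariant

Let G = Pin(2), let ℍ be its standard representation, and let ℝ̃ be its sign representation. Braces { , }^G denote equivariant stable maps.

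Let M be a closed simply connected spin 4-manifold with signature −16k and b⁺ = b. Let f̂ be a spin lift of a diffeomorphism acting trivially on H²(M). The Seiberg–Witten map of the mapping torus defines the family Bauer–Furuta invariant in {S¹₊ ∧ S^{kℍ}, S^{bℝ̃}}^G.

Here the bundle H⁺ is trivialized by projection to a fixed maximal positive subspace. Trivializations of quaternionic bundles over S¹ are unique up to homotopy. The stable splitting S¹₊ ≃ S⁰ ∨ S¹ gives two components: the ordinary invariant BF(M), and

BF₁(M,f̂) ∈ {S^{1+kℍ}, S^{bℝ̃}}^G.

We use the following known facts.

**(a)** BF₁ depends only on the smooth isotopy class of f̂, and it vanishes on the identity [KM, Li, LM].

**(b)** If f̂ is the identity on the ball used to form a connected sum, then BF₁(M#M′, id#f̂) = BF(M) ∧ BF₁(M′,f̂). This is the family version of Bauer's gluing theorem [BF, KM, Li, LM].

**(c)** For a homotopy K3 surface X, the underlying nonequivariant class res BF(X) is the Hopf element η [BF, MSz].

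**(d)** For the nontrivial lift −1 of the identity of such an X, res BF₁(X,−1) = η² ≠ 0 [KM].

Collapse onto a tubular neighbourhood of a free orbit defines a stable G-map S¹ → G₊. It induces the transfer tr, which takes nonequivariant maps to G-maps of degree one higher. It satisfies tr(1)·y = tr(res y). We have res tr(1) = 0 in π₁ˢ = ℤ/2, because G consists of two identically framed circles.

### 4.2. The invariant of the involution

**Proposition 4.1.** *For either lift ι̂, the class BF₁(Z,ι̂) is an odd multiple of tr(1).*

*Proof.* The Seiberg–Witten map of Z is equivariant for Ĝ = G ×_{±1} ⟨ι̂⟩. Its finite-dimensional approximation is a Ĝ-map

f: S^{V⊕U₊} → S^{V⊕U₋},

where V consists of forms and U_± of spinors. Identifying forms by d⁺, we may take f to be the identity on S^V. The spaces U_± are modules of equal dimension over ℍ ⊗_ℝ ℂ = M₂(ℂ), so they are isomorphic. Hence f defines an element of the Burnside ring of Ĝ.

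This ring has a basis of Euler characteristics [Ĝ/H], indexed by conjugacy classes of closed subgroups H with finite Weyl group. The H-fixed degrees are triangular in this basis [LMS, Ch. V].

If H fixes no nonzero spinor, then deg f^H = 1. Otherwise H ∩ G = 1, so H is trivial, equal to ⟨±iι̂⟩, or conjugate to ⟨σ⟩. In the first two cases H is centralized by the circle in G, so its Weyl group is infinite. The Weyl group of ⟨σ⟩ has order 4. Therefore

[f] = 1 + n[Ĝ/⟨σ⟩],  deg f^σ = 1+4n.

Since |deg f^σ| = |deg(Z)|, Proposition 3.2 shows that n is odd.

The family invariant is obtained from f by taking the mapping torus of ι̂. This operation is additive and sends 1 to the constant family. It sends [Ĝ/⟨σ⟩] to the fibrewise Euler characteristic of a bundle over S¹ with fibre Ĝ/⟨σ⟩ ≅ G. The monodromy of this bundle is right multiplication by j⁻¹.

The fibrewise Euler characteristic is the Pontryagin–Thom collapse followed by the zero section of the vertical tangent bundle. We may replace that section by any G-invariant vertical vector field. Since j acts by −1 on the Lie algebra of G, such fields are sections of the Möbius bundle over S¹. Choose one with a single transverse zero, and scale it up. The resulting map is supported near one free orbit, along which it is transverse to zero. So it represents ±tr(1). ∎

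### 4.3. Survival in K3

**Proposition 4.2.** *The class tr(η) is nonzero in {S^{1+ℍ}, S^{3ℝ̃}}^G.*

*Proof.* The cofibration S(ℍ)₊ → S⁰ → S^ℍ gives an exact sequence

{S², S^{3ℝ̃}}^G —r→ {S² ∧ S(ℍ)₊, S^{3ℝ̃}}^G —∂→ {S^{1+ℍ}, S^{3ℝ̃}}^G.

We first show that r = 0. The tom Dieck splitting [LMS, Ch. V] writes the first group as a sum over conjugacy classes of closed subgroups H. The summand for H is π₂ˢ of the homotopy orbits of a suspension of (S^{3ℝ̃})^H.

If H ⊂ S¹, this fixed set is S³ and the summand vanishes. Otherwise the fixed set is S⁰. By naturality, every element of the first group is the product of a class in π₂^G(S⁰) with the inclusion S⁰ → S^{3ℝ̃}. This inclusion becomes null on S(ℍ)₊, because x ↦ x̄ix is an equivariant map S(ℍ) → S(3ℝ̃). Hence r = 0, and ∂ is injective.

Next we identify the middle group. The group G acts freely on S(ℍ) with quotient ℝP², and ℝ̃ descends to the tautological line bundle ℓ. Since TℝP² ⊕ ℝ ≅ 3ℓ, Atiyah duality gives

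{S² ∧ S(ℍ)₊, S^{3ℝ̃}}^G ≅ {S² ∧ (ℝP²)^{−3ℓ}, S⁰} ≅ π₁ˢ(ℝP²₊).

The free orbit defining the transfer may be chosen in S(ℍ). So tr(η) = ∂(y), where y is the image of η under the map π₁ˢ(pt₊) → π₁ˢ(ℝP²₊). This map is split injective. Thus y ≠ 0, and tr(η) ≠ 0. ∎

*Proof of Theorem A.* Isotope ι to a diffeomorphism h that is the identity near a ball. By Proposition 2.1, we may regard h as a diffeomorphism of D⁴. Let ĥ be its lift that is the identity near the boundary. By (a), (b), (c) and Proposition 4.1,

BF₁(X,ĥ) = BF(X) ∧ BF₁(Z,ι̂) = tr(η).

Suppose h is smoothly isotopic to the identity of X. Then ĥ is isotopic to one of the two lifts ±1 of the identity. The lift +1 is excluded by Proposition 4.2. The lift −1 is excluded by (d), since res tr(η) = η · res tr(1) = 0.

The Alexander trick shows that h is topologically isotopic to the identity. Classes supported in a ball are central, by the disc theorem. Finally h² is trivial, because ι² = 1 and π₀Diff(D⁴,∂) ≅ Mod(S⁴). ∎

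## 5. An invariant for the Enriques surface

### 5.1. Periods

Let X be the K3 surface and Y = X/ε. Write

L = H²(X;ℤ) = U ⊕ Λ ⊕ εΛ,  Λ = U′ ⊕ E₈(−1).

Here U and U′ are hyperbolic planes, and ε acts by −1 on U. Let e,f be the standard basis of U, and let L^± be the eigenlattices of ε. A *root* is a vector of square −2. Let Δ be the infinite set of roots in L⁻.

Marked K3 surfaces with a Kähler class have a fine moduli space. It consists of the pairs (κ,[Ω]) of a period and an orthogonal positive class such that no root is orthogonal to both [BHPV, Ch. VIII].

Consider the locus where κ ∈ L⁺_ℝ and Ω ∈ L⁻_ℂ. Since L⁺ contains no roots, the roots remove only subsets of codimension at least two. So the locus has four components, determined by the half-cone containing κ and the orientation given by Ω. Let 𝓑 be the component containing our surface. The involution ε acts freely on the family over 𝓑.

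Let Γ be the group of isometries of L that commute with ε and preserve 𝓑. Equivariant parallel transport realizes every element of Γ by a diffeomorphism commuting with ε.

The centralizer of ε acts transitively on Δ [Nam]. The isometries −1 and (−1_U) ⊕ id preserve ±(e−f), and they permute the four components transitively. Hence **Γ acts transitively on Δ/±**.

### 5.2. Definition of Φ

Fix δ ∈ Δ and twist the spinor bundles by the line bundle with c₁ = δ. Since ε\*δ = −δ, the involution ε has an antiunitary lift σ compatible with Clifford multiplication.

As X is simply connected, we can multiply σ by a function to arrange σ² = ±1. The Dirac operator has complex index 2+δ²/2 = 1, which is odd, so σ² = 1. Any other such lift is e^{iθ}σ with θ invariant, and is conjugate to σ by e^{iθ/2}.

Consider the σ-invariant Seiberg–Witten equations, which are Nakamura's Pin⁻(2)-monopole equations on Y [Na]. A parameter p = (g,ν) consists of an invariant metric and an anti-invariant self-dual form. Since L⁻ has signature (2,10), the moduli space has expected dimension 1−2 = −1.

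Let H_g be the plane of anti-invariant self-dual harmonic forms. Orthogonal projection identifies it with a fixed positive plane ℂ ⊂ L⁻_ℝ. Let w(p) ∈ ℂ be the H_g-component of ν+2πδ. With the usual sign convention, reducible solutions exist exactly when w(p) = 0. The map w is a homotopy equivalence from {w ≠ 0} to ℂ∖0.

Let γ be a generic path in {w ≠ 0} with no solutions at its endpoints. Let n(γ) be the number of solutions along γ, modulo 2. By compactness and transversality, n(γ) is invariant under homotopies in {w ≠ 0} that fix the endpoints.

**Lemma 5.1.** *For a loop γ, n(γ) equals the winding number of w∘γ modulo 2.*

*Proof.* It suffices to check one generating loop. Fix g, and choose a real connection A whose real Dirac operator is onto. Such an A exists: if the cokernel is nonzero then so is the kernel, and by unique continuation a small real 1-form supported near one free orbit of ε reduces the cokernel.

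Take a small disc of parameters transverse to {w = 0}, centred at the parameter with reducible solution (A,0). In Coulomb gauge, the parametrized equations are regular at this point, with tangent space ker D_A ≅ ℝ. The residual gauge group ±1 acts by reflection, so the quotient is locally a half-interval.

For a generic such disc, the parametrized moduli space is therefore a compact 1-manifold. Its boundary consists of one reducible point and the solutions over the boundary circle. So the latter are odd in number. ∎

Let f ∈ 𝒯, and let f̃ be its lift acting trivially on L. Choose a generic path γ from p to f̃_\*p. Then w∘γ is a loop, and we put

Φ_δ(f) = n(γ) + wind(w∘γ) ∈ ℤ/2.

By Lemma 5.1, this is independent of γ. Changing p adds a path and its reversed f̃-translate, whose contributions cancel. An isotopy of f adds a path with no solutions and constant w. Concatenating paths shows that Φ_δ is a homomorphism.

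By naturality, Φ_{kδ}(kfk⁻¹) = Φ_δ(f) for any diffeomorphism k commuting with ε. Taking k = ε gives Φ_{−δ} = Φ_δ.

For fixed f, only finitely many Φ_δ(f) are nonzero. To see this, use one path of metrics with ν = 0. A solution along it bounds |δ⁺|, and δ² = −2, so only finitely many δ have solutions. The loop of planes H_g bounds a compact disc of positive planes. Only finitely many roots are orthogonal to a plane in that disc, so almost all winding numbers vanish.

We obtain a homomorphism

Φ: 𝒯 → ⊕_{δ∈Δ/±} (ℤ/2)[δ].

### 5.3. Projective twists

Consider the double covers X_t of ℙ¹ × ℙ¹ given by

z² = F(x,y) + t,  ε(x,y,z) = (−x,−y,−z).

Here F is a general polynomial of bidegree (4,4) with F(−x,−y) = F(x,y) and F(0,0) = 0. For small t ≠ 0, X_t is a K3 surface and ε acts freely. The surface X₀ has a single node.

In equivariant Morse coordinates near the node, t = z₁²+z₂²+z₃² and ε = −1. Thus ε is antipodal on the vanishing sphere R̃, and the class δ of R̃ lies in Δ. The quotient R ⊂ Y is a projective plane.

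The Dehn twist along R̃ descends to the *projective twist* τ_R, which is the monodromy of X_t/ε. It is supported in a neighbourhood N ≅ DT\*ℝP² and commutes with the SO(3)-action there. The square of the Dehn twist along R̃ is isotopic to the identity within a neighbourhood of R̃ [Se]. Hence τ_R² ∈ 𝒦.

**Proposition 5.2.** *We have Φ(τ_R²) = [δ], and X ∖ R̃ is simply connected.*

*Proof.* Put t = u². Over a small circle in the u-plane, use the invariant Ricci-flat metrics in the class κ pulled back from 𝒪(1,1), and take ν = 0.

The Weitzenböck formula excludes irreducible solutions for every δ′ ∈ Δ. There are no reducible solutions either, since no root is orthogonal to both κ and the period. So only the winding number contributes.

The period Ω_u extends holomorphically over u = 0, by simultaneous resolution. The plane H_g is spanned by Re Ω_u and Im Ω_u. Therefore

Φ_{δ′}(τ_R²) = ord_{u=0}(δ′·Ω_u) mod 2.

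Suppose δ′·Ω₀ = 0. By Riemann–Roch, ±δ′ is effective on the resolution of X₀. It has κ-degree zero, so it is supported on the exceptional curve, and δ′ = ±δ.

Near the node, Ω_u is a unit times the residue of dz₁dz₂dz₃/(z₁²+z₂²+z₃²−u²). Rescaling z by u gives δ·Ω_u = cu+O(u²) with c ≠ 0. This proves the first claim.

The complement X ∖ R̃ is diffeomorphic to X₀ minus its node. Projection to the second factor ℙ¹ has genus-one general fibre, and every fibre has a reduced component. So the fundamental group is a quotient of that of the general fibre [No, Lemma 1.5], and is abelian. Finally H₁(X ∖ R̃) = 0, because δ is primitive. ∎

Since Γ is transitive on Δ/±, every δ ∈ Δ is the class of such an R̃. Thus Φ is surjective on 𝒦.

## 6. Topologically trivial elements

We use two known theorems.

*Disc embedding* [FQ, §5.1]. Let M be a 4-manifold with finite fundamental group. Let D be a properly immersed disc and H a framed immersed sphere, with equivariant intersection numbers λ(H,H) = μ(H) = 0 and λ(D,H) = 1. Then the framed boundary of D bounds a topologically embedded disc with a product neighbourhood.

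*Light bulb theorem* [ST]. Let two homotopic embedded spheres in a smooth orientable 4-manifold M have a common framed embedded dual sphere. Then they are isotopic if their Freedman–Quinn invariant vanishes. For π₁M = ℤ/2, this invariant is represented by a mod 2 count of double points with nontrivial group element. The count is taken on a generic track of a based homotopy in M × ℝ × I.

**Proposition 6.1.** *Let R be as in §5.3, with class δ. Let S ⊂ Y be a smooth (−2)-sphere whose lifts have classes s and εs. Assume:*

1. *the complement in X of the two lifts of S is simply connected;*
2. *there is n ∈ L such that δ, s, εs, n, εn form a basis of a primitive sublattice, and n is orthogonal to all five;*
3. *δ·s is even.*

*Then S′ = τ_R²(S) is topologically isotopic to S, and the Dehn twists satisfy τ_{S′}τ_S⁻¹ ∈ ℰ.*

*Proof. Step 1: the fundamental group.* Make S transverse to R, and let C ⊂ X be the preimage of R ∪ S. By assumption 1 and Proposition 5.2, the finitely generated group π₁(X ∖ C) is generated by finitely many meridians of R. It is also generated by finitely many meridians of S.

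A finger move of S through R is a smooth isotopy of S that makes one chosen pair of meridians commute (Casson; see [FQ, Ch. 1]). After finitely many such moves, π₁(X ∖ C) is abelian. It then equals coker(H²(X) → H²(C)), which vanishes by assumption 2.

So the exterior M of R ∪ S has π₁M = ℤ/2. Every class of L orthogonal to δ, s and εs is represented by a sphere in its universal cover.

*Step 2: a topological dual.* Represent n by an immersed sphere H in M. Since n² = n·εn = 0, we have λ(H,H) = 0. Add cusps to make H framed. Then 2μ(H) = 0 in ℤ[ℤ/2], so μ(H) = 0.

A meridian of S bounds an immersed disc D in M. By assumption 2, there is a sphere H′ in M with λ(H′,H) = 1. Tubing D into translates of H′, we arrange λ(D,H) = 1.

The union of D and the normal disc of S lifts to the spin manifold X, so its normal Euler number is even. Add cusps to make it zero. Disc embedding now gives a topological sphere S\* with a product neighbourhood. It is disjoint from R and meets S transversely once. For N small, it is also dual to S′.

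A neighbourhood of N ∪ S, together with this topological 2-handle, has a smooth structure extending the given one. By [FQ, §8.2], it extends to a smooth structure on the complement Y′ of finitely many points of Y. In Y′, the spheres S, S′ and S\* are smooth.

*Step 3: the Freedman–Quinn invariant.* We may assume that S ∩ N is a union of k fibre discs. Here k ≡ δ·s mod 2, so k is even.

For one fibre D₁, choose a homotopy in N, relative to the boundary, from D₁ to τ_R²(D₁). One is obtained by projecting the isotopy upstairs. Choose a generic track of it in N × ℝ × I, and carry this track to the other fibres by SO(3).

Now build a track from S to S′. First raise the k discs to widely separated heights in ℝ. Then run the k tracks, and finally lower the discs. The double points are k copies of those of a single track. Since k is even, the Freedman–Quinn invariant vanishes.

By the light bulb theorem, S and S′ are isotopic in Y′. Hence so are their Dehn twists. These isotopies have compact support, so they extend to topological isotopies of Y. ∎

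*Proof of Theorem B.* Choose roots r,r′ ∈ E₈(−1) ⊂ Λ with r·r′ = 1, and put s = r+2e. The classes s, r′, εs, εr′ span a primitive negative definite sublattice Q of type A₂ ⊕ A₂.

We first realize s by a sphere. Choose very general positive vectors κ ∈ L⁺_ℝ ∩ Q^⊥ and β ∈ L⁻_ℝ ∩ Q^⊥. Choose a positive vector α ∈ L⁻_ℝ, orthogonal to β, with α·s > 0 and α·r′ > 0. Normalize lengths, and choose the signs of κ and β, so that (κ,[α+iβ]) ∈ 𝓑.

Rotate the hyperkähler structure so that α is the Kähler class. The Picard lattice becomes Q, and ε becomes antiholomorphic. The simple roots s, r′, −εs, −εr′ are classes of smooth rational curves. These curves form two disjoint chains, exchanged by ε.

The curves in classes s and r′ therefore descend to embedded spheres in Y that meet transversely once. Call the first one S. The second kills the meridian of S, so assumption 1 of Proposition 6.1 holds.

Let n ∈ U′ be primitive and isotropic. For k ∈ ℤ, put

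δ_k = e − f + k(n−εn) ∈ Δ,

and choose R_k as in §5.3 with class δ_k. Assumption 2 holds with this n. Assumption 3 holds because δ_k·s = −2. Set

S_k = τ_{R_k}²(S),  f_k = τ_{S_k}τ_S⁻¹ = τ_{R_k}² · τ_S τ_{R_k}⁻² τ_S⁻¹.

By Proposition 6.1, S_k is topologically isotopic to S and f_k ∈ ℰ. Since 𝒦 is normal in Mod(Y), we also have f_k ∈ 𝒦.

A lift of τ_S acts on L as the product of the reflections in s and εs. By Proposition 5.2 and naturality,

Φ(f_k) = [δ_k] + [δ_k − 2(s−εs)].

All the roots appearing here are distinct up to sign, so the Φ(f_k) are linearly independent. Thus Φ(𝒦 ∩ ℰ) is infinite. A finitely generated group has finite image in ⊕ℤ/2, so none of 𝒯, 𝒦, ℰ is finitely generated.

Finally, smoothly isotopic (−2)-spheres have isotopic Dehn twists. The f_k are distinct, so the S_k are pairwise not smoothly isotopic. ∎

## References

[AB] M. Arabadji, R. İ. Baykur, *Nielsen realization in dimension four and projective twists*, Adv. Math. 463 (2025).

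[Ba] D. Baraglia, *Non-trivial smooth families of K3 surfaces*, Math. Ann. 387 (2023).

[BF] S. Bauer, M. Furuta, *A stable cohomotopy refinement of Seiberg–Witten invariants I*; S. Bauer, *II*, Invent. Math. 155 (2004).

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.

[BK] D. Baraglia, H. Konno, *Irreducible 4-manifolds can admit exotic diffeomorphisms*, Duke Math. J. 175 (2026).

[Ch] J. C. Cha, *Topological mapping class groups of non-simply connected 4-manifolds*, arXiv:2610.26400.

[FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton, 1990.

[KM] P. Kronheimer, T. Mrowka, *The Dehn twist on a sum of two K3 surfaces*, Math. Res. Lett. 27 (2020).

[Li] J. Lin, *Isotopy of the Dehn twist on K3#K3 after a single stabilization*, Geom. Topol. 27 (2023).

[LM] J. Lin, A. Mukherjee, *Family Bauer–Furuta invariant, exotic surfaces, and Smale conjecture*, arXiv:2110.09686.

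[LMS] L. G. Lewis, J. P. May, M. Steinberger, *Equivariant Stable Homotopy Theory*, Lecture Notes in Math. 1213.

[Lo] E. Looijenga, *Teichmüller spaces and Torelli theorems for hyperkähler manifolds*, Math. Z. 298 (2021).

[Mi] J. Miyazawa, *A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic P²-knots*, arXiv:2312.02041.

[MOY] T. Mrowka, P. Ozsváth, B. Yu, *Seiberg–Witten monopoles on Seifert fibered spaces*, Comm. Anal. Geom. 5 (1997).

[MS] W. Meeks, P. Scott, *Finite group actions on 3-manifolds*, Invent. Math. 86 (1986).

[MSz] J. Morgan, Z. Szabó, *Homotopy K3 surfaces and mod 2 Seiberg–Witten invariants*, Math. Res. Lett. 4 (1997).

[Na] N. Nakamura, *Pin⁻(2)-monopole invariants*, J. Differential Geom. 101 (2015).

[Nam] Y. Namikawa, *Periods of Enriques surfaces*, Math. Ann. 270 (1985).

[No] M. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).

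[NS] P. Naylor, H. Schwartz, *Gluck twisting roll spun knots*, Algebr. Geom. Topol. 22 (2022).

[Ra] S. Raman, *A smooth Birman–Hilden theory for hyperkähler manifolds*, arXiv, February 2024.

[S4] *Exotic diffeomorphisms and psc metrics on the 4-sphere*, arXiv:2611.37808.

[Se] P. Seidel, *Lectures on four-dimensional Dehn twists*, in Lecture Notes in Math. 1938.

[ST] R. Schneiderman, P. Teichner, *Homotopy versus isotopy: spheres with duals in 4-manifolds*, Duke Math. J. 171 (2022).

[T4] *Infinitely many nonisotopic symplectic forms on the four-torus*, arXiv:2612.10462.
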